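# The scaling limit of the Lupu–Werner metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lupu and Werner measure a path in a metric graph by the local time at zero that the Gaussian free field accumulates along it. We prove their conjecture that in two dimensions this pseudo-metric converges to a conformally invariant metric on the clusters of the critical Brownian loop soup, and that the limit is a function of the soup. The result holds on every compact bordered surface, with mixed Dirichlet and free boundary conditions, and the limit does not depend on the approximating graphs. In a simply connected domain we identify the limit with the CLE₄ metric.

## 1. Introduction

### 1.1 The problem and previous results

Lupu and Werner [LW, §4.1 and §4.3] made two conjectures about the scaling limit of their pseudo-metric.

**(I)** In a simply connected domain, the distances to the boundary converge, jointly with the sign clusters, to the time labels that Werner and Wu [WeW] attach to the loops of CLE₄.

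**(II)** On a bordered Riemann surface with Dirichlet and free boundary arcs, the whole pseudo-metric converges to a conformally invariant metric on the loop-soup clusters, which is measurable with respect to the soup. In a simply connected domain it is the CLE₄ metric. The squared distance between two Dirichlet parts is exponential, with mean twice their extremal distance.

The best previous results are the following.

- For the square lattice, Lupu [L2] proved that the outer boundaries of the outermost clusters converge to CLE₄.
- Aru, Lupu and Sepúlveda proved convergence of first passage sets [ALS2] and of sign clusters [ALS3] in planar domains. With the Lévy identity of [LW], the former gives the limiting law of the balls around the boundary. Aru and Sepúlveda [AS] studied the continuum Lévy identity.
- Kammerer, Kavvadias, Miller and Tian [K1–K3] recently constructed the metric on non-nested CLE₄ in a simply connected domain, as the limit of CLE$_\kappa$ graph distances when $\kappa\downarrow4$. They proved that it is unique and determined by the loops. An earlier construction by Sheffield, Watson and Wu is unpublished.

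As far as I know, convergence of the Lupu–Werner metric was open even in a disc, and no candidate limit had been constructed on a general surface. This paper proves (I) and (II).

### 1.2 Setting

Let $M$ be a compact connected smooth Riemannian surface, possibly with boundary. Write $d$ for its distance and $\mathcal E(f)=\int_M|\nabla f|^2$ for $f\in H^1(M)$. A *continuum* is a compact connected set with more than one point.

Fix a union $A=A^1\cup\dots\cup A^p$ of $p\ge1$ disjoint continua. This is the Dirichlet set, and $\partial M\setminus A$ is free. The setting of (II) is the case $A\subset\partial M$. A bounded finitely connected plane domain $U$ without punctures is the case where $M$ is a large flat torus and $A=M\setminus U$.

Let $\mu=\int_M\int_0^\infty p_t(x,x)\,\mathbb P^t_{x,x}\,\frac{dt}t\,dx$ be the loop measure of reflected Brownian motion on $M$. Let $\mathcal L$ be a Poisson process of intensity $\mu/2$ on the loops avoiding $A$. Two loops are equivalent if a finite chain of intersecting loops joins them. A *cluster* is the closure of the union of an equivalence class. Let $\mathcal C$ be the family of all clusters.

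We approximate $M$ by finite simple weighted graphs with vertex sets $V_n\subset M$, graph distances $d_n$, energies $\mathcal E_n$ and mesh $\varepsilon_n\to0$. Functions on $V_n$ are extended to be constant on Voronoi cells. We assume the following, for some constant $c_0$.

**(G1)** Conductances lie in $[c_0^{-1},c_0]$, the set $V_n$ is $c_0\varepsilon_n$-dense, and $c_0^{-1}d\le\varepsilon_nd_n\le c_0d$ on $V_n$.

**(G2)** If $f_n\to f$ in $L^2$, then $\liminf\mathcal E_n(f_n)\ge\mathcal E(f)$, where $\mathcal E=\infty$ off $H^1$. Every smooth $f$ is a uniform limit of functions $f_n$ with $\mathcal E_n(f_n)\to\mathcal E(f)$.

The square lattice with unit conductances satisfies these conditions. Every $M$ also has such approximations. Cut $M$ into smooth triangles lying in conformal charts, and use $\varepsilon_n\mathbb Z^2$ in each chart. Along the seams, adjust the vertices to form a net and join nearby ones by unit conductances. By (G1), limits of bounded energy lie in $H^1$. The lower bound in (G2) holds in each triangle, and the seams contribute $O(\varepsilon_n)$ to the energy of a smooth function.

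Let $\Gamma_n$ be the associated metric graph. Draw its edges as shortest curves in $M$, with crossings allowed. Distances, diameters and Hausdorff limits of subsets of $\Gamma_n$ refer to their images in $M$.

Choose connected compact sets $A^i_n\subset\Gamma_n$ with $A^i_n\to A^i$, and put $A_n=\bigcup_iA^i_n$. Let $\phi$ be the Gaussian free field (GFF) on $\Gamma_n$ vanishing on $A_n$. Couple it as in [L1] with the loop soup $\mathcal L_n$ of intensity $1/2$. Then $\phi^2/2$ is the occupation field, and the clusters $\mathcal C_n$ are the closures of the components of $\{\phi\ne0\}$.

The Lupu–Werner distance $\delta_n(x,y)$ is the least local time at zero of $\phi$ along a path from $x$ to $y$. Travel inside $A_n$ costs nothing. Thus each $A^i_n$ is one point of the metric space, as the boundary is in [LW, §4.1]. I do not treat the variant in which travel along the boundary is forbidden.

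Compact sets carry the Hausdorff topology, and loops the uniform topology modulo reparametrisation. Families of loops or clusters are point measures, tested against bounded continuous functions that vanish at small diameters. We write $\delta_n\to\delta$ if the epigraphs converge in $M^2\times[0,\infty]$. This means that $\liminf\delta_n(x_n,y_n)\ge\delta(x,y)$ whenever $(x_n,y_n)\to(x,y)$, and that $\delta_n(x_n,y_n)\to\delta(x,y)$ for some such sequence. This topology is compact. Its use for random metrics follows [DG].

### 1.3 Results

**Theorem 1.** There is a lower semicontinuous pseudo-metric $\delta:M^2\to[0,\infty]$ which is a measurable function of $\mathcal C$ and has the following properties.

(a) For every approximation as above, $(\mathcal L_n,\mathcal C_n,\delta_n)\to(\mathcal L,\mathcal C,\delta)$ in law.

(b) Jointly with this, $\delta_n(X_n,X_n')\to\delta(X,X')$. Here each of $X,X'$ is either a cluster, approximated by the corresponding discrete cluster, or a deterministic continuum, approximated by deterministic connected sets.

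(c) $\delta$ induces a finite metric on $\mathcal C\cup\{A^1,\dots,A^p\}$.

(d) Let $f:M\setminus A\to M'\setminus A'$ be a conformal diffeomorphism such that $x\to A^i$ if and only if $f(x)\to A'^i$. Then $f$ almost surely carries the metric of $\mathcal C$ to the metric of $f(\mathcal C)$.

(e) If the components of $A$ are split into two nonempty groups $A^-$ and $A^+$, then $\delta(A^-,A^+)^2$ is exponential, with mean twice the extremal distance between $A^-$ and $A^+$.

Now let $U$ be a bounded simply connected plane domain. The outer boundaries $\ell(X)$ of the outermost clusters form a CLE₄ [SW]. Let $D$ be the metric of [K1–K3], normalised so that its distances to $\partial U$ are the labels in (6.1) below. Following [K1], put
$$D^\partial(\ell,\ell')=\min\{D(\ell,\ell'),\ D(\ell,\partial U)+D(\ell',\partial U)\}.$$

**Theorem 2.**

(a) The pairs $(\ell(X),\delta(X,\partial U))$, for outermost $X$, form a CLE₄ with its Werner–Wu labels.

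(b) Almost surely $\delta(X,X')=D^\partial(\ell(X),\ell(X'))$ for all outermost $X,X'$.

The proof of Theorem 1 uses no SLE theory. The papers [K1–K3] are used only for Theorem 2(b).

**The main idea.** As in [SS, GM], we compare two candidate limits $\delta^1,\delta^2$ that are conditionally independent given $\mathcal C$. The method of comparison is new. Grow a $\delta^1$-ball $E_t$ from a set $K$, and a $\delta^2$-ball $F_u$ from a set $K'$. In each variable separately, the effective conductance $C(E_t,F_u)$ is the same explicit Markov process, and it explodes when the balls meet. We construct functions $w_k$ whose integral along this process tends to $1$. Then
$$\iint w_k\big(C(E_t,F_u)\big)\,dt\,du$$
tends to $\delta^1(K,K')$ if we integrate first in $u$, and to $\delta^2(K,K')$ if we integrate first in $t$. So the two distances are equal.

## 2. The conductance process

Subsets of $\Gamma_n$ are taken compact, with finitely many components. Let $C_n(E,F)$ be the effective conductance, which is infinite if $E$ and $F$ meet, and let $R_n=1/C_n$. Write $\mathbf P^S$ for the law of the field and the soup with Dirichlet set $S$.

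The *hull* $H_n(K)$ is the union of $K$ and the clusters meeting it. The *ball* is $B^n_t(K)=\{x:\delta_n(K,x)\le t\}$. We use four known facts.

**(F1)** ([L1]) Let $T$ be a random set such that $\{T\subset O\}$ depends only on $\phi|_O$ for each open $O$, and such that $\phi=0$ on $\partial T$. Under $\mathbf P^S$, given $T$ and $\phi|_T$, the field off $T$ has law $\mathbf P^{S\cup T}$. This applies to hulls, balls and their finite unions.

**(F2)** ([LW, §3.1]) For disjoint $E,F$,
$$\mathbf P^{E\cup F}\big(\delta_n(E,F)>s\big)=e^{-s^2C_n(E,F)/2}.$$

**(F3)** ([LW, Proposition 1 and §3.3]) Under $\mathbf P^S$, let $\Lambda_a$ be the set of points joined to $S$ by a path on which $\phi\ge-a$. Then $(\Lambda_a)_{a>0}$ has the law of $(B^n_a(S))_{a>0}$. Moreover $R_n(x,S)-R_n(x,\Lambda_a)$ has the law of $T_a\wedge R_n(x,S)$, where $T_a$ is the hitting time of $a$ by standard Brownian motion.

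**(F4)** ([ALS2, §2]) Add an independent Poisson process of excursions from $S$, with intensity $a^2/2$ times the excursion measure. That measure gives mass $C_n(S,X)$ to the excursions hitting $X$. The closed union of $S$, the excursions and the clusters they hit has the law of $\Lambda_a$.

Put $e_s(c)=e^{-s^2c/2}$. Under $\mathbf P^{E\cup F}$ define $Z_u=C_n(E,B^n_u(F))\in(0,\infty]$. The events $\{\delta_n(E,F)>u+s\}$ and $\{\delta_n(E,B^n_u(F))>s\}$ coincide. So by (F1) and (F2), $Z$ is a nondecreasing Markov process with
$$\mathbb E_c\,e_s(Z_u)=e_{s+u}(c),\qquad s>0.\tag{2.1}$$
These Laplace transforms determine the transition kernels. The kernels do not depend on the graph, and they are weakly continuous in $(u,c)$.

Define
$$q_s(c)=sc\,e^{-s^2c/2},\qquad w_k=\frac1k\sum_{j=1}^kq_{2^{-j}},\qquad b_k(c)=\min\Big\{2,\sqrt{(3+c)/k}\Big\}.$$
Each $w_k$ is bounded and continuous on $(0,\infty]$, with $w_k(\infty)=0$.

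**Lemma 3.** $\ \mathbb E_c\big|\int_0^\infty w_k(Z_u)\,du-1\big|\le b_k(c)$.

*Proof.* Let $J_s=\int_0^\infty q_s(Z_u)\,du$. Differentiating (2.1) in $s$ gives $\mathbb E_cq_s(Z_u)=q_{s+u}(c)$, so $\mathbb E_cJ_s=e_s(c)$. Put $\sigma=\sqrt{s^2+t^2}$. For $s\le t$ the Markov property gives
$$\mathbb E_c[J_sJ_t]=\mathbb E_c\int_0^\infty(q_se_t+q_te_s)(Z_u)\,du=\frac{s+t}{\sigma}\,e_\sigma(c)\le1+\frac st .$$
Hence $Y=\int_0^\infty w_k(Z_u)\,du$ satisfies $\mathbb EY^2\le1+3/k$ and $1-c/(6k)\le\mathbb EY\le1$. It follows that $\mathbb E(Y-1)^2\le(3+c)/k$ and $\mathbb E|Y-1|\le2$. ∎

## 3. Convergence of conductances and clusters

A nonempty compact set is *$r$-thick* if all its components have diameter at least $r$. A *regular* set is a finite union of continua. An *approximation* of a thick set $K$ is a sequence of uniformly thick sets $K_n\subset\Gamma_n$ with $K_n\to K$.

The *standard* approximation is the union of the graph balls of a fixed large radius around the vertices within $c_0\varepsilon_n$ of $K$. It contains every point drawn in $K$, and it is connected if $K$ is. We use it unless another is specified.

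For each $m$, fix finitely many closed $d$-balls of radius $2^{-m}$ whose interiors cover $M$, and call them *cells*. Let $[E]_m$ be the union of the level-$m$ cells meeting $E$. Then $E\subset\operatorname{int}[E]_m$.

When we pass to a subsequence, we use a Skorokhod representation that includes any countable family of tight auxiliary variables that we need.

### 3.1 Conductances

For compact $E,F\subset M$, put
$$C(E,F)=\inf\{\mathcal E(f):f\in H^1\cap C^0,\ f|_E=0,\ f|_F=1\}.$$
This is finite exactly when $E\cap F=\emptyset$, and it is the reciprocal of the extremal distance. The next lemma is a discrete form of a classical fact of planar potential theory.

**Lemma 4.** Let $E_n,F_n\subset\Gamma_n$ be $r$-thick. There are constants $c,c_r>0$ for which the following hold, with $g_n(s)=c\log\frac1{s+\varepsilon_n}-c_r$.

(i) $C_n(E_n,F_n)\ge g_n(d(E_n,F_n))$.

(ii) Suppose the sets are disjoint. Let $h$ equal $0$ on $E_n$, equal $1$ on $F_n$, and be harmonic elsewhere. Then $|h(x)-h(y)|^2g_n(d(x,y))\le C_n(E_n,F_n)$.

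(iii) If $E_n\to E$ and $F_n\to F$, then $C_n(E_n,F_n)\to C(E,F)\in(0,\infty]$. Moreover $C$ is continuous on pairs of $r$-thick sets.

*Proof.* (i) Work in a bi-Lipschitz chart to a disc or half-disc, around a point of $E_n$ closest to $F_n$. Consider the concentric circles or arcs of radii $jb\varepsilon_n$, for integers $j$ and a large constant $b$. Those with radii between a constant multiple of $d(E_n,F_n)+\varepsilon_n$ and a constant depending on $r$ meet both sets. By (G1), they are shadowed by disjoint graph paths from $E_n$ to $F_n$, the $j$th having $O(j)$ edges. These paths in parallel have conductance at least $c\sum_j1/j$.

(ii) Suppose $h(x)<h(y)$. By the maximum principle, the component of $x$ in $\{h\le h(x)\}$ contains a component of $E_n$. Likewise the component of $y$ in $\{h\ge h(y)\}$ contains a component of $F_n$. Apply (i) and the Dirichlet principle to these two sets.

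(iii) Along a subsequence with bounded conductances, (ii) gives a uniform limit $f$ of the potentials. It is continuous, and equals $0$ on $E$ and $1$ on $F$. By (G2),
$$C(E,F)\le\mathcal E(f)\le\liminf C_n(E_n,F_n).$$

Conversely, approximate any admissible function by a smooth one, uniformly and in $H^1$. Apply (G2), then truncate and rescale. This gives $\limsup C_n(E_n,F_n)\le C(E,F)$.

When $C(E,F)$ is finite, it is therefore attained by the nonconstant $f$, so it is positive. Continuity of $C$ follows by a diagonal argument. ∎

### 3.2 Large clusters avoid the Dirichlet set

**Lemma 5.** For all $r,\rho>0$,
$$\lim_{\eta\to0}\ \limsup_{n\to\infty}\ \sup_{S\ r\text{-thick}}\mathbf P^S\big(\text{some cluster }X\text{ has }\operatorname{diam}X\ge\rho,\ d(X,S)\le\eta\big)=0.$$

*Proof.* We first reduce to the case $\operatorname{diam}S\le\rho/4$. Cover $M$ by finitely many balls of radius $\rho/16$. For each ball, intersect $S$ with the concentric closed ball of radius $\rho/8$, and keep the components that meet the smaller ball. The nonempty sets $S'$ so obtained are $\min(r,\rho/16)$-thick and cover $S$. The soup off $S$ is a subset of the soup off $S'$. So it suffices to treat each $S'$.

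Let $X$ be as in the statement. It contains a connected set $X'$ of diameter at least $\rho/8$ at distance at least $\rho/4$ from $S$. A Lipschitz test function gives $C_n(S,X')\le b$, for some $b=b(\rho)$.

Let $h$ be the potential equal to $0$ on $S$ and $1$ on $X'$. By Lemma 4(ii), for large $n$ we have $h\ge1/2$ within a fixed distance of $X'$. So $h(x)\ge1/2$ at some point $x$ of a deterministic net $N\subset V_n$ whose size is bounded in terms of $r$ and $\rho$.

Let $v=G_S(x,\cdot)-G_{S\cup X'}(x,\cdot)$, where $G$ denotes the Green function. Then
$$\mathcal E_n(v,h)=h(x),\qquad \mathcal E_n(v)=R_n(x,S)-R_n(x,S\cup X').$$
By Cauchy–Schwarz, $R_n(x,S)-R_n(x,S\cup X)\ge1/(4b)$.

Take $a=g_n(\eta)^{-1/2}$. By Lemma 4(i), given the soup, the excursions in (F4) hit $X$ with probability at least $1-e^{-1/2}>1/3$. By (F4) and (F3), the probability in the statement is therefore at most
$$3|N|\,\mathbb P\big(T_a\ge1/(4b)\big)\le6|N|\,a\sqrt b .$$
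This tends to zero as $n\to\infty$ and then $\eta\to0$. ∎

### 3.3 Clusters

Write $\mathcal C_K$ for the family of clusters meeting $K$, and $H(K)$ for the union of $K$ with these clusters. The next result extends the cluster convergence of [L2, ALS3] to our setting.

**Proposition 6.** Let $S_n\to S$ be $r$-thick sets. Under $\mathbf P^{S_n}$, the pair $(\mathcal L_n,\mathcal C_n)$ converges in law to the Brownian soup in $M\setminus S$ and its clusters. These clusters are disjoint from each other and from $S$, and only finitely many exceed any given diameter.

If $K_n$ approximates a regular set $K$, then jointly the clusters meeting $K_n$ converge to $\mathcal C_K$, and $H_n(K_n)\to H(K)$.

*Proof.* **Step 1: loops.** Use the areas of Voronoi cells as the speed measure of the walk. This only reparametrises the loops. By (G1) and [CS], the graphs satisfy volume doubling and the Poincaré inequality with uniform constants. By [De], their heat kernels obey uniform Gaussian and Hölder estimates.

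Sequences bounded in $L^2$ and in energy are precompact in $L^2$. So (G2) gives Mosco convergence, and hence convergence of the semigroups [Mo]. Thus the heat kernels converge locally uniformly on $(0,\infty)\times M^2$, and the bridges converge.

Consider the loops of diameter greater than $\rho$ that avoid a fixed ball. By the heat kernel bounds, those with very small or very large duration have uniformly small mass. Hence, for almost all $\rho$ and $\eta$, the loop measures converge on the loops of diameter greater than $\rho$ at distance greater than $\eta$ from $S$.

By Lemma 5, the other loops of diameter greater than $\rho$ avoiding $S_n$ are unlikely to occur when $\eta$ is small. They therefore have small mass. Metric-graph loops stay within $O(\varepsilon_n)$ of their random-walk traces. So $\mathcal L_n\to\mathcal L$, and the mean number of loops of diameter greater than $\rho$ is bounded.

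**Step 2: large clusters contain large loops.** Cover $M$ by finitely many balls $Q$ of radius $\rho/8$. Suppose a cluster of diameter at least $\rho$ consists of loops of diameter at most $\eta$, with $\eta$ small. It meets some $Q_n$. Deleting the loops that meet $Q_n$ leaves a chain of diameter at least $\rho/4$ within distance $\eta$ of $Q_n$. By Lemma 5 this is unlikely. In particular, the number of clusters of diameter at least $\rho$ is tight.

**Step 3: large clusters are separated.** If a loop $\gamma$ is added to the soup, its cluster is $H_n(\gamma)$. By (F1) and Lemma 5, other large clusters are unlikely to come close to $S_n\cup H_n(\gamma)$, uniformly over $\gamma$ of diameter at least $\eta$. The Mecke formula and Steps 1–2 show that the distances between large clusters are tight away from zero.

Pass to a subsequence along which $(\mathcal L_n,\mathcal C_n)\to(\mathcal L,\mathcal C^*)$. The members of $\mathcal C^*$ are disjoint from each other and from $S$, and each contains a loop. Each loop $\gamma$ lies in a member $X^*(\gamma)$. By disjointness, its Brownian cluster $X(\gamma)$ is contained in $X^*(\gamma)$.

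**Step 4: the reverse inclusion.** First, a loop that meets a Brownian cluster almost surely belongs to it. Indeed, Brownian motion, reflected or not, immediately encloses its starting point. So when it hits the closure of a fixed nontrivial path-connected set, it hits the set itself. The Mecke formula gives the claim.

Fix $\rho,\theta,\eta>0$. For a union $P$ of level-$m$ cells, let $N_P$ count the loops $\gamma\in\mathcal L$ of diameter greater than $\rho$ with $[X(\gamma)]_m=P$. Only connected $P$ of diameter greater than $\rho$ matter. The number $N_P$ is a function of the loops meeting $\operatorname{int}P$.

Call $P$ *bad at stage $n$* if the loops of $\mathcal L_n$ avoiding $P_n$ form a cluster of diameter at least $\theta$ within distance $\eta$ of $P_n$. We may assume that the indicators of these events converge. Call $P$ *bad* if the limit is $1$.

By Poisson independence, this event is independent of $N_P$. By Lemma 5, its probability is at most some $\omega(\eta)$ that does not depend on $P$ or $m$ and tends to $0$ with $\eta$. Hence
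$$\mathbb P(\text{some bad }P\text{ has }N_P>0)\le\omega(\eta)\,\mathbb E\,\#\{\gamma:\operatorname{diam}\gamma>\rho\}.\tag{3.1}$$

Let $\gamma$ have diameter greater than $\rho$, and let $P=[X(\gamma)]_m$. Each of the finitely many loops of diameter greater than $\eta/4$ lies in $X(\gamma)$ or at positive distance from it. So for large $m$, and then large $n$, all discrete loops meeting $P_n$ lie within $3\eta/4$ of $X(\gamma)$.

The cluster of the approximating loop $\gamma_n$ consists of such loops, together with clusters of loops avoiding $P_n$ that are attached to them. If $P$ is not bad, the attached clusters have diameter less than $\theta$. Then $X^*(\gamma)$ lies within $\eta+\theta$ of $X(\gamma)$. Use (3.1) and let $m\to\infty$, then $\eta\to0$, then $\theta,\rho\to0$. This gives $\mathcal C^*=\mathcal C$.

Finally, by (F1) and Lemma 5, large clusters that miss $K_n$ stay away from $H_n(K_n)$. This gives the last assertion. ∎

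Since only finitely many clusters exceed a given diameter,
$$H([E]_m)\to E\quad\text{for every compact }E\text{ with }H(E)=E.\tag{3.2}$$

## 4. Uniqueness

A *test set* is a regular set whose topological boundary in $M$ misses $A$. Each $A^i$ is then in its interior or disjoint from it.

Let $\delta:M^2\to[0,\infty]$ be a random lower semicontinuous function coupled with $\mathcal C$. Put $\delta(E,F)=\min_{E\times F}\delta$ and $B_t(K)=\{x:\delta(K,x)\le t\}$. These balls are compact and right-continuous in $t$. Call $\delta$ *admissible* if the following hold.

**(A1) Geometry.** Almost surely:

- $\delta$ is a pseudo-metric, and its balls $B_t(x)$ are connected;
- for $x\ne y$, $\delta(x,y)=0$ exactly when $x$ and $y$ lie in the same cluster or the same $A^i$;
- if $\delta(x,y)=s+t<\infty$, some $z$ has $\delta(x,z)=s$ and $\delta(z,y)=t$.

Also $\mathbb E\,\delta(K,K')<\infty$ for test sets $K,K'$.

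**(A2) Locality.** For test sets $K,P$ and $t\ge0$, the conditional measure
$$\mathbb P\big(B_t(K)\in\cdot\,,\ B_t(K)\subset\operatorname{int}P\mid\mathcal C\big)$$
is a function of $\mathcal C_P$.

**(A3) Conductance law.** Let $P,K$ be disjoint test sets with $A\subset P\cup K$. Given $\mathcal C_{P\cup K}$, the process $u\mapsto C(H(P),B_u(K))$ has the law of $Z$ started from $C(H(P),H(K))$.

**Theorem 7.** Two admissible metrics that are conditionally independent given $\mathcal C$ are almost surely equal. Consequently there is at most one admissible coupling, and in it $\delta$ is a measurable function of $\mathcal C$.

*Proof.* Call the metrics $\delta^1$ and $\delta^2$.

**Step 1: distances between test sets.** Fix disjoint test sets $K,K'$ with $A\subset K\cup K'$. Put
$$E_t=B^1_t(K),\qquad F_u=B^2_u(K'),\qquad T^i=\delta^i(K,K'),$$
$$Y_k(E)=\int_0^\infty w_k\big(C(E,F_u)\big)\,du,\qquad I_k=\int_0^\infty Y_k(E_t)\,dt.$$
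We show that $I_k\to T^1$ in $L^1$.

If $t\ge T^1$, then $E_t$ meets $K'$, so $Y_k(E_t)=0$. If $t<T^1$, then $E_t$ misses $H(K')$ by (A1), so $C(E_t,H(K'))<\infty$.

Fix $t$. Let $P$ be a union of level-$m$ cells that contains $K$ and misses $K'$. It is a test set, and $A\subset P\cup K'$. Put
$$h_P=\mathbb P([E_t]_m=P\mid\mathcal C),\qquad \chi_P=\mathbf 1\{H(P)\cap H(K')=\emptyset\}.$$
Both are functions of $\mathcal C_{P\cup K'}$, the first by (A2) for $\delta^1$. Use conditional independence, then (A3) for $\delta^2$ and Lemma 3:
$$\begin{aligned}\mathbb E\big[\mathbf 1_{[E_t]_m=P}\,\chi_P\,|Y_k(H(P))-1|\big]&=\mathbb E\big[h_P\,\chi_P\,|Y_k(H(P))-1|\big]\\&\le\mathbb E\big[h_P\,\chi_P\,b_k\big(C(H(P),H(K'))\big)\big].\end{aligned}$$
Sum over $P$. With $G_m=H([E_t]_m)$, this gives
$$\mathbb E\big[|Y_k(G_m)-1|;\ G_m\cap H(K')=\emptyset\big]\le\mathbb E\big[b_k\big(C(G_m,H(K'))\big);\ G_m\cap H(K')=\emptyset\big].$$

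Now let $m\to\infty$. By (A1), $H(E_t)=E_t$, so $G_m\to E_t$ by (3.2). Since $G_m\supset E_t$, the indicator of $\{G_m\cap H(K')=\emptyset\}$ tends to that of $\{t<T^1\}$.

Every component of $G_m$ contains a component of $K$. So these sets are uniformly thick, and the conductances converge by Lemma 4. The integrand of $Y_k(G_m)$ is bounded and vanishes for $u\ge T^2$, so $Y_k(G_m)\to Y_k(E_t)$. Fatou's lemma and bounded convergence give
$$\mathbb E\big[|Y_k(E_t)-1|;\ t<T^1\big]\le\mathbb E\big[b_k\big(C(E_t,H(K'))\big);\ t<T^1\big].$$
The right side is at most $2\,\mathbb P(t<T^1)$, and it tends to $0$ as $k\to\infty$. Since $\mathbb ET^1<\infty$, integration in $t$ gives $\mathbb E|I_k-T^1|\to0$.

By Fubini's theorem, $I_k$ is unchanged when $(\delta^1,K)$ and $(\delta^2,K')$ are exchanged. So also $I_k\to T^2$. Hence $T^1=T^2$ almost surely.

**Step 2: all distances.** Step 1 holds simultaneously for all eligible finite unions of cells. For $y\notin A\cup\{x\}$, apply it to $K=[A\cup\{x\}]_m$ and $K'=[\{y\}]_m$, and let $m\to\infty$. By lower semicontinuity,
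$$\delta^1(A\cup\{x\},y)=\delta^2(A\cup\{x\},y).$$
Taking $x\in A$ shows that $a(y)=\delta^i(A,y)$ does not depend on $i$. Therefore
$$\min\{\delta^1(x,y),a(y)\}=\min\{\delta^2(x,y),a(y)\}\quad\text{for all }x,y.\tag{4.1}$$

The two metrics have the same balls around $A$. For either metric, the balls around $A^j$ shrink to $A^j$ as the radius tends to zero. Hence $B^1_h(A^j)=B^2_h(A^j)$ for all $j$ and all small $h$.

Suppose $0<\delta^1(x,y)<\infty$, and let $h=\delta^1(x,y)/N$ with $N$ large. By (A1), there are points $x=x_0,\dots,x_N=y$ with $\delta^1(x_i,x_j)=|i-j|h$.

If $a(x_i)>h$, then (4.1) gives $\delta^2(x_{i-1},x_i)=h$. Otherwise $x_i\in B^1_h(A^j)$ for some $j$, and this happens for at most three indices for each $j$. For such an index, $x_{i-1}$ and $x_i$ both lie in $B^2_{2h}(A^j)$, so $\delta^2(x_{i-1},x_i)\le4h$.

Thus $\delta^2(x,y)\le\delta^1(x,y)+12ph$. Let $N\to\infty$. The zero sets agree by (A1), so $\delta^2\le\delta^1$ everywhere. The reverse inequality follows by symmetry. ∎

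## 5. Proof of Theorem 1

By Proposition 6 and compactness, every subsequence has a further subsequence along which $(\mathcal L_n,\mathcal C_n,\delta_n)\to(\mathcal L,\mathcal C,\delta)$ for some lower semicontinuous $\delta$. We show that $\delta$ is admissible.

Let $\mathcal K$ be any countable family of regular sets with deterministic approximations, containing all finite unions of cells. After a further extraction, we may assume that
$$B^n_s(K_n)\to\beta_s(K),\qquad\delta_n(K_n,K'_n)\to\Delta(K,K')\in[0,\infty]$$
for all $K,K'\in\mathcal K$ and rational $s\ge0$. Epigraph convergence gives $\beta_s(K)\subset B_s(K)$ and $\Delta(K,K')\ge\delta(K,K')$.

### 5.1 Touching balls

Let $E=B^n_s(K_n)$ and $F=B^n_t(K'_n)$. Then $\delta_n(K_n,K_n')\le s+t+\delta_n(E,F)$.

Suppose $\delta_n(E,F)>(p+1)h$. Each $A^i_n$ is contained in $E\cup F$ or disjoint from it. Among those disjoint from it, add to $E$ the ones that can be reached from $E$ by successive jumps of length at most $h$ between such components. Add the rest to $F$. The two enlarged sets are at distance greater than $h$.

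There are at most $2^p$ possible assignments. By (F1), (F2) and monotonicity of conductance,
$$\mathbb P\big(\delta_n(K_n,K'_n)>s+t+(p+1)h\mid E,F\big)\le2^pe^{-h^2C_n(E,F)/2}.$$
By Lemma 4, $C_n(E,F)\to C(\beta_s(K),\beta_t(K'))\ge C(K,K')>0$. So $\Delta(K,K')$ has a Gaussian tail. The limiting conductance is infinite when the two sets meet, so almost surely
$$\beta_s(K)\cap\beta_t(K')\ne\emptyset\quad\Longrightarrow\quad\Delta(K,K')\le s+t.\tag{5.1}$$

We claim that for rational $s$,
$$\delta(K,y)<s\quad\Longrightarrow\quad y\in\beta_s(K).\tag{5.2}$$
Choose $x\in K$ and a rational $s'$ with $\delta(x,y)<s'<s$. Let $Q$ be a cell with $y\in\operatorname{int}Q$. By epigraph convergence, $x\in\beta_{s'}(Q)\cap\beta_0(K)$. So $\Delta(K,Q)\le s'$ by (5.1), and $\beta_s(K)$ meets $Q$. Shrinking $Q$ proves (5.2).

Together, (5.1) and (5.2) give
$$\delta_n(K_n,K'_n)\to\delta(K,K').\tag{5.3}$$
They also give $B^n_t(K_n)\to B_t(K)$ at each continuity point $t>0$ of the monotone family $t\mapsto B_t(K)$. So, for almost every deterministic $t$, this convergence holds almost surely.

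### 5.2 The axioms

**(A3).** For large $n$, the sets $P_n,K_n$ are disjoint and cover $A_n$. Condition on $H_n(P_n\cup K_n)$ and the field on it. By (F1), the process $u\mapsto C_n(H_n(P_n),B^n_u(K_n))$ then has the law of $Z$ started from $C_n(H_n(P_n),H_n(K_n))$.

The hulls and the clusters in them converge by Proposition 6. The balls converge by §5.1, and the conductances by Lemma 4. Since the kernels (2.1) are weakly continuous, the conditional finite-dimensional laws pass to the limit at almost all times. Right-continuity gives all times.

**(A2).** Let $g$ be a continuous function of a compact set, supported on the sets contained in $\operatorname{int}P$. Then $g(B^n_t(K_n))$ depends only on $\phi|_{P_n}$. Given $H_n(P_n)$ and the field on it, the remaining clusters have their law under $\mathbf P^{A_n\cup H_n(P_n)}$.

Proposition 6 applies to every convergent thick sequence of Dirichlet sets. So this conditional law converges to the law of the Brownian clusters in $M\setminus(A\cup H(P))$, which depends only on $\mathcal C_P$. Hence $g(B_t(K))$ and $\mathcal C\setminus\mathcal C_P$ are conditionally independent given $\mathcal C_P$, for almost every $t$. Right-continuity and a monotone class argument give (A2).

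**(A1).** Symmetry and $\delta(x,x)=0$ are clear. Integrability follows from (5.3) and the Gaussian tail.

For the triangle inequality, let $\delta(x,y)<s$ and $\delta(y,z)<t$, with $s,t$ rational. Take cells $Q\ni x$ and $Q'\ni z$. By (5.2), $y\in\beta_s(Q)\cap\beta_t(Q')$. So $\delta(Q,Q')\le s+t$ by (5.1). Shrink the cells and use lower semicontinuity.

If $\delta(x,y)<\infty$, take discrete geodesics from $x_n\to x$ to $y_n\to y$ whose lengths tend to $\delta(x,y)$. A Hausdorff limit of these paths is connected and lies in $B_{\delta(x,y)}(x)$. So balls are connected. Limits of intermediate points on these paths give the required points $z$.

Partition $M$ into classes: the clusters, the sets $A^i$, and the remaining single points. By Proposition 6, $\delta$ vanishes within each class. Let $x,y$ be in different classes. Let $F$ be the class of $y$, and let $E$ be the union of the class of $x$ with $A\setminus F$. By (3.2), for large $m$ the sets $[E]_m$ and $[F]_m$ are test sets that cover $A$ and have disjoint hulls. By (2.1), $Z$ started from a finite value does not explode immediately. So (A3), applied to the countably many eligible pairs of unions of cells, gives $\delta(x,y)>0$.

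### 5.3 Conclusion

Every subsequential limit, for every approximation, is admissible. By Theorem 7 they are all the same measurable function of $\mathcal C$. This proves measurability and (a).

Equation (5.3) proves (b) for deterministic sets. Together with (F2) and Lemma 4, it also proves (e).

We next prove (b) for clusters. Write $K^\eta$ for the points of $\Gamma_n$ within distance $\eta$ of $K$. For $r,h>0$,
$$\lim_{\eta\to0}\limsup_{n\to\infty}\sup_{K,K'}\mathbb P\Big(\delta_n(K,K')>\min\{\delta_n(K^\eta,K'^\eta)+h,\ 1/\eta\}\Big)=0,\tag{5.4}$$
where $K,K'$ range over connected sets of diameter at least $r$. Otherwise there would be violating sequences with $\eta_n\to0$, $K_n\to K$ and $K_n'\to K'$. This would contradict (5.3), because $\delta(K,K')$ is finite and at most $\liminf\delta_n(K_n^{\eta_n},K_n'^{\eta_n})$.

Adding two loops $\gamma,\gamma'$ to the soup does not change $|\phi|$ off their ranges. So it changes neither $\delta_n(\gamma,\gamma')$ nor $\delta_n(\gamma^\eta,\gamma'^\eta)$. By the Mecke formula, (5.4) therefore holds simultaneously for all pairs of loops of $\mathcal L_n$ of diameter at least $r$. It holds likewise for one loop and one deterministic set.

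Given clusters $X,X'$, choose loops $\gamma\subset X$ and $\gamma'\subset X'$ with approximations $\gamma_n,\gamma_n'$. Then $\delta_n(X_n,X_n')=\delta_n(\gamma_n,\gamma_n')$, and
$$\limsup_n\delta_n(\gamma_n^\eta,\gamma_n'^\eta)\le\delta(X,X')\le\liminf_n\delta_n(\gamma_n,\gamma_n').$$
With (5.4), this gives convergence in probability to a finite limit. The mixed case is identical. This proves (b), and (c) follows from (A1).

For (d), $f$ extends to a homeomorphism between the spaces obtained by collapsing each Dirichlet component to a point. Since these components are connected, it induces a correspondence of test sets, hulls and connected balls. It preserves the loop measure up to reparametrisation. It preserves the conductances in (A3), because $\mathcal E$ is conformally invariant. So the image of $\delta$ is admissible for $(M',A')$, and Theorem 7 applies. ∎

**Markov property.** Let $P\supset A$ be a deterministic continuum. Given $\mathcal C_P$, the other clusters and their distances to $H(P)$ have the same law as in the model with Dirichlet set $H(P)$. To see this, take connected approximations $P_n\supset A_n$, and apply (F1) and Theorem 1 along $H_n(P_n)\to H(P)$.

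## 6. Proof of Theorem 2

By conformal invariance we may take $U$ to be a square.

### 6.1 Distances to the boundary

We recall the results used. For a zero-boundary continuum GFF $\Phi$ and $s>0$, the first passage set $\mathbb A_{-s}(\Phi)$ is the unique connected local set containing $\partial U$ with the following property: given the set, $\Phi+s$ is a positive measure on it plus a zero-boundary GFF off it. It is a function of $\Phi$ and increases with $s$. With $\lambda=\sqrt{\pi/8}$, the set $\mathbb A_{-2\lambda}(\Phi)$ contains a CLE₄ carpet [ALS1].

On the square lattice, $(\phi,\Lambda_s)$ converges in law to $(\Phi,\mathbb A_{-s}(\Phi))$ [ALS2]. By (F3) and §5.1, the family $(B_s(A)\cap\overline U)_s$ therefore has the law of $(\mathbb A_{-s}(\Phi))_s$, for $s$ in a countable dense set.

Let $(\ell,t_\ell)$ be a CLE₄ with its Werner–Wu labels. Given the labelled loops with $t_\ell\le s$, the other loops, relabelled by $t_\ell-s$, form independent labelled ensembles in the simply connected components of the unexplored region $U_s$ [WeW]. Moreover, if the $\Phi_\ell$ are independent zero-boundary GFFs inside the loops, then
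$$\Phi=\sum_\ell\mathbf 1_{\operatorname{int}\ell}\,(\Phi_\ell+2\lambda-t_\ell)\tag{6.1}$$
is a zero-boundary GFF in $U$ [WaW, Theorem 1.2.2].

It follows that $\Phi+s$ is conditionally a zero-boundary GFF in $U_s$. Remove $U_s$ from $\overline U$. Inside each loop with $t_\ell\le s$, also remove the complement of $\mathbb A_{-(2\lambda+s-t_\ell)}(\Phi_\ell)$. What remains is a connected local set with the property characterising $\mathbb A_{-s}(\Phi)$. Hence
$$\mathbb A_{-s}(\Phi)\cap\operatorname{int}\ell=\emptyset\ \text{ for }s<t_\ell,\qquad\mathbb A_{-s}(\Phi)\supset\mathbb A_{-2\lambda}(\Phi_\ell)\ \text{ for }s>t_\ell.\tag{6.2}$$

Couple this construction with $(\mathcal C,\delta)$ so that $B_s(A)\cap\overline U=\mathbb A_{-s}(\Phi)$ for all $s$ in the dense set. Fix a loop $\ell$, and let $W\subset\mathbb A_{-2\lambda}(\Phi_\ell)$ be the CLE₄ carpet with outer boundary $\ell$. By (6.2), $\delta(A,\cdot)\ge t_\ell$ on $\operatorname{int}\ell$, with equality on $W\setminus\ell$.

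Let $x\in W\setminus\ell$. By (A1), for large $k$ there is a point $z_k$ with $\delta(z_k,x)=1/k$ and $\delta(A,z_k)<t_\ell$. These points lie outside $\operatorname{int}\ell$. A limit point $z$ therefore satisfies $z\ne x$ and $\delta(z,x)=0$. So $x$ lies in a cluster.

The set $W$ is a Sierpiński carpet [SW, Wh], so $W\setminus\ell$ is path-connected and dense in $W$. By Sierpiński's theorem, a continuum has no nontrivial partition into countably many closed sets. Hence $W$ lies in a single cluster $X$. Thus $\ell\subset X$ and $\delta(X,A)=t_\ell$.

Consequently, for each rational point $z$, the interior of the loop $\ell$ around $z$ is contained in the interior of the outer boundary of the outermost cluster around $z$. Both curves have the law of the CLE₄ loop around $z$. Their conformal radii are ordered and have the same law, so the curves coincide. This proves (a).

### 6.2 Distances between loops

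We use the following properties of $D$, from the axioms and main theorems of [K1, K3].

1. The Werner–Wu labels are a measurable function of the loops.
2. The balls around loops are connected and right-continuous. The balls of radii $t,u$ around $\ell,\ell'$ meet exactly when $D(\ell,\ell')\le t+u$. The distance from a loop to a set is the radius at which its ball first meets the set.
3. Let $V\subset U$ be deterministic and simply connected. Remove from $V$ the loops not contained in $V$, together with their interiors. In each remaining component $V_j$, the loops and their distances to $\partial V_j$ conditionally form a labelled CLE₄.

By a *polygon* we mean a Jordan domain with polygonal boundary, rational vertices and closure in $U$. Let $V$ be a polygon and let $P=M\setminus V$. The sets $V_j$ are components of $M\setminus H(P)$.

Apply the Markov property of §5.3 to $P$, and then to $M\setminus V_j$, which is its own hull. By part (a), property 3 holds for $\delta$ as well. By property 1, the two sets of labels in $V_j$ coincide.

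For either metric, a ball started in $V_j$ reaches $\partial V_j$ and $\partial V$ at the same radius, because it contains every cluster or loop that it touches. So, almost surely,
$$\delta(X,\partial V)=D(\ell(X),\partial V)\quad\text{for all polygons }V\text{ and outermost }X\subset V.\tag{6.3}$$

We claim that, for distinct outermost clusters,
$$\delta(X,X')=\sup\{\delta(X,\partial V)+\delta(X',\partial V')\},\tag{6.4}$$
where the supremum is over disjoint polygons $V\supset X$ and $V'\supset X'$. Balls contained in $V$ and $V'$ are disjoint and miss $\partial U$. This gives the inequality $\ge$.

For the other inequality, put $L=\delta(X,X')$. Call a radius $t$ *good* for $X$ if $B_t(X)\subset U$ and $X'$ lies in the unbounded component of its complement in the plane. Define good radii for $X'$ symmetrically. The good radii form intervals containing $0$.

If $t+u<L$, then $B_t(X)$ and $B_u(X')$ are disjoint continua, and at most one of them meets $\partial U$. Say $B_t(X)\subset U$. If $t$ is not good, then $B_u(X')$ lies in a bounded complementary component of $B_t(X)$, and so $u$ is good. Hence the lengths of the two intervals of good radii add up to at least $L$.

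For each $L'\in(0,L)$ we can therefore choose good radii with $t+u=L'$. The two balls are disjoint and neither surrounds the other, so they lie in disjoint polygons. This proves (6.4).

By property 2, the same argument gives (6.4) with $D^\partial$ on the left and $D$ on the right. Now (6.3) gives (b). ∎
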